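\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
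\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\perf}{\mathsf{perf}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\cdh}{\mathsf{cdh}}
\newcommand{\too}{\longrightarrow}

\title[$K$-regularity of smooth and proper dg categories]{$K$-regularity of smooth and proper dg categories via cell attachments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth and proper dg category over a regular ring is $K$-regular: its non-connective $K$-theory is unchanged when polynomial variables are adjoined. We also prove that the Dundas--Goodwillie--McCarthy theorem holds with coefficients in any smooth and proper dg category, over any base ring. No $t$-structure, weight structure or geometric realization is assumed. It follows that non-commutative mixed motives embed fully faithfully in their $\bbA^1$-homotopy category, and that the Chern character controls the infinitesimal deformations of $K$-theory classes. The method also shows that $NK_i(A)=0$ for $i\geq d$, for any ring $A$ of weak global dimension at most $d$.
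\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection*{Smooth and proper dg categories}
Let $k$ be a commutative ring. A dg category over $k$ is \emph{smooth} if its diagonal bimodule is perfect, and \emph{proper} if its complexes of morphisms are perfect over $k$. Dg categories with both properties are the non-commutative counterpart of smooth projective varieties.

Cisinski and Tabuada showed in \cite{CT1} that non-connective $K$-theory $\bbK$ is co-represented by the unit in the category of localizing motives; see also \cite{BGT}. They showed in \cite{CT2} that, if $\cU$ denotes the universal localizing invariant and $\cA$ is smooth and proper, then
\begin{equation}\label{eq:corep}
\bbR\Hom(\,\cU(\cA),\,\cU(\cB)\,)\simeq\bbK(\cA^{\op}\otimes\cB)\,.
\end{equation}
The thick subcategory generated by the motives of smooth and proper dg categories is Kontsevich's category of \emph{non-commutative mixed motives}. By \eqref{eq:corep}, studying it amounts to studying the $K$-theory of these dg categories.

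Two theorems govern the $K$-theory of a smooth variety. One is Quillen's homotopy invariance \cite{Quillen}, proved by d\'evissage in the noetherian abelian category of coherent sheaves. The other is the theorem of Goodwillie and Dundas--Goodwillie--McCarthy on nilpotent thickenings \cite{Good2,DGM}, proved for connective rings and globalized by Zariski descent. They have been extended to stable categories with a suitable bounded $t$-structure \cite{AGH,BL} and with a bounded weight structure \cite{ES}, respectively. A smooth and proper dg category comes with neither structure, and it has no affine cover. To our knowledge, neither theorem was known for such a dg category unless it carries the relevant structure or is built from examples that do, such as schemes. We prove both in general.

\subsection*{Homotopy invariance}
\begin{theorem*}[Thm.\,\ref{thm:regular}]
Let $k$ be a regular noetherian ring or a valuation ring, and $\cA$ a smooth and proper dg category over $k$. For every $n\geq 0$, the natural map
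$$\bbK(\cA)\too\bbK(\cA[t_1,\ldots,t_n])$$
is an equivalence of spectra.
\end{theorem*}

Properness is used only through a one-sided bound. Over a field, the theorem holds for every dg algebra of finite Hochschild dimension whose cohomology vanishes in very negative degrees. In particular it holds for every ordinary algebra of finite Hochschild dimension, whether or not it is coherent. For rings with no base and no coherence assumption we obtain the following.

\begin{theorem*}[Thm.\,\ref{thm:weak}]
If $A$ is an associative ring of weak global dimension at most $d$, then $\bbK_i(A)\simeq\bbK_i(A[t])$ for all $i\geq d$.
\end{theorem*}

\subsection*{Nilpotent invariance}
Following Land and Tamme \cite{LT1}, a localizing invariant $E$ is called \emph{truncating} if $E(R)\simeq E(H^0R)$ for every connective dg algebra $R$. The Dundas--Goodwillie--McCarthy theorem says that the fiber of the cyclotomic trace $\bbK\to TC$ is truncating.

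\begin{theorem*}[Thm.\,\ref{thm:truncating}]
Let $k$ be any commutative ring and $\cA$ a smooth and proper dg category over $k$. If $E$ is a truncating invariant, then so is $E(\cA\otimes-)$.
\end{theorem*}

This is a property of smooth and proper dg categories rather than a formal fact about motives: Efimov \cite{Efimov1} has shown that localizing motives are not generated by connective rings.

\subsection*{Applications}
Let $\cA$ be smooth and proper over $k$. We deduce the following statements in Section~\ref{sec:applications}.
\begin{itemize}
\item[(i)] If $k$ is regular noetherian, then $\bbK(\cA)$ agrees with homotopy $K$-theory $KH(\cA)$, and $\bbA^1$-localization is fully faithful on non-commutative mixed motives.
\item[(ii)] If $I$ is a nilpotent ideal of a $k$-algebra $R$, the relative $K$-theory of $\cA\otimes R\to\cA\otimes R/I$ is relative topological cyclic homology. In characteristic zero, a class in $\bbK_n(\cA\otimes R/I)$ lifts to $\cA\otimes R$ if and only if its Chern character does.
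\item[(iii)] If $k$ is noetherian of finite dimension, then $\bbK(\cA)$ is the homotopy pullback of $KH(\cA)$ and $TC(\cA)$ over the cdh-sheafification of $TC$.
\end{itemize}
These are comparison theorems. We prove no finiteness or vanishing statement for the groups $\bbK_n(\cA)$ themselves.

\subsection*{Strategy of the proof}
Both main proofs have two steps. We first treat coefficient algebras concentrated very far from degree zero, so far that the bounded amplitude of $\cA$ and of its diagonal does no harm. We then return to degree zero by an induction in which $\cA$ plays no role.

For homotopy invariance, the basic operation is to attach a cell to a dg algebra $R$, that is, to adjoin a free variable $\xi$ with prescribed differential. The effect on a localizing invariant is measured by an augmented algebra, the \emph{link} of the cell, whose augmentation ideal is $R[-|\xi|-1]$ (Proposition~\ref{prop:link}). If $R$ is coconnective, the link is built from cells of degree larger than $|\xi|$. So an invariant which ignores cells of large degree ignores all cells of non-negative degree, including the variable of $k[t]$ (Proposition~\ref{prop:descent}). To treat cells of large degree, we resolve the diagonal of $\cA$. This replaces one cell with coefficients in $\cA$ by many cells with coefficients in $k$, and a theorem of Burklund and Levy \cite{BL} applies to their links.

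For nilpotent invariance, we enlarge the category of perfect modules by some non-perfect ones, so that it acquires a generator with connective endomorphisms. This does not change relative invariants (Proposition~\ref{prop:enlarge}), and it settles the case of highly connected extensions.

Several ingredients come from earlier work. Proposition~\ref{prop:link} is an elementary instance of the analysis of pushouts by Land and Tamme \cite{LT2}, and it extends the classical description of $NK$ by nilpotent endomorphisms \cite{Wald}. The induction in the connective direction is \cite[Lemma~3.1]{LMMT}, and Proposition~\ref{prop:descent} is a coconnective counterpart of it. The parallel between the two directions is a theme of \cite{Efimov2}. Lemma~\ref{lem:generator} uses the weight decompositions of Bondarko and Pauksztello \cite{Bondarko,Pauk}.

\section{Preliminaries}

\subsection{Notations}
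Complexes are graded cohomologically. A complex \emph{lies in degrees $\geq c$} if its cohomology vanishes in degrees $<c$, and similarly for $\leq c$. A dg algebra is \emph{connective} if it lies in degrees $\leq0$.

A complex $X$ of $k$-modules has \emph{Tor-amplitude $\geq c$} if $X\otimes^{\mathbb L}_kM$ lies in degrees $\geq c$ for every $k$-module $M$. This property is stable under extensions and filtered colimits, and the bounds add under tensor products.

Tensor products are derived, except in explicit formulas, where the factors will be homotopically flat. We write $\cD(R)$ for the stable $\infty$-category of right modules over a dg algebra $R$, and $\perf(R)$ for its compact objects. We pass freely between dg categories up to Morita equivalence and small idempotent complete $k$-linear stable $\infty$-categories.

A \emph{localizing invariant} is a functor from dg categories over $k$ to spectra which inverts Morita equivalences and sends exact sequences to fiber sequences. Unlike \cite{CT1}, we do not require it to preserve filtered colimits; if it does, we call it \emph{finitary}. For instance, $\bbK$ is finitary. If $E$ is a (finitary) localizing invariant, then so is $E(\cA\otimes-)$ for every $\cA$.

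\begin{notation}
Given a morphism $R\to S$, we write $E(S\,|\,R)$ for the cone of $E(R)\to E(S)$.
\end{notation}

\subsection{Finiteness conditions}
A smooth and proper dg category is Morita equivalent to a smooth and proper dg algebra \cite{TV}. We may therefore work with a dg algebra $A$, which we take homotopically flat over $k$. We put $A^e=A^{\op}\otimes_kA$.

\begin{definition}\label{def:hdim}
We say that $A$ has \emph{Hochschild dimension $\leq b$} if there is a quasi-isomorphism of dg bimodules $\rho:Q\to A$ with the following property. As a graded $A^e$-module, $Q$ is free on a well-ordered basis $(q_\lambda)$ with $|q_\lambda|\geq-b$, and each $dq_\lambda$ lies in the submodule generated by the $q_\mu$ with $\mu<\lambda$.
\end{definition}

\begin{lemma}\label{lem:hdim}
The dg algebra $A$ has finite Hochschild dimension if it is smooth, or if it is an ordinary algebra of finite projective dimension over $A^e$. If $A$ has finite Hochschild dimension, then so does $A[t]$.
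\end{lemma}
\begin{proof}
If $A$ is smooth, it is a retract in $\cD(A^e)$ of a finite semi-free module $W$. Let $e:W\to W$ be a chain map representing the corresponding idempotent. We take for $Q$ the mapping telescope of $W\stackrel{e}{\to}W\stackrel{e}{\to}\cdots$, whose basis lies in a bounded range of degrees. In the second case, Eilenberg's swindle turns a projective resolution of finite length into a free one of finite length. For $A[t]$, we tensor $Q$ with the Koszul resolution of the diagonal of $k[t]$.
\end{proof}

\begin{definition}
The ring $k$ is \emph{stably regular coherent} if, for every $r\geq0$, the ring $k[t_1^{\pm1},\ldots,t_r^{\pm1}]$ is coherent and its finitely presented modules are perfect.
\end{definition}

Regular noetherian rings have this property. So do valuation rings, because Laurent polynomial rings over them are coherent \cite[\S7.3]{Glaz} and of finite weak dimension.

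\subsection{Results from the literature}
\begin{theorem}[{Burklund--Levy \cite[Thms.\,1.1 and 1.3]{BL}}]\label{thm:BL}
\leavevmode
\begin{itemize}
\item[(i)] Let $N$ be a dg algebra lying in degrees $\geq0$. Assume that $H^0N$ is left regular coherent, and that $\tau^{\geq1}N$ has Tor-amplitude $\geq1$ as a right $H^0N$-module. Then $\bbK_i(H^0N)\simeq\bbK_i(N)$ for $i\geq0$.
\item[(ii)] Let $G:\cE\to\cE'$ be an exact functor between small idempotent complete stable $\infty$-categories, whose image generates $\cE'$ as a thick subcategory. Assume that $\cE$ has a bounded $t$-structure and that $G$ is fully faithful on mapping spaces between objects of the heart. Then $\cE'$ has a bounded $t$-structure, and $\bbK_i(\cE)\simeq\bbK_i(\cE')$ for $i\geq0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:BL}
Let $k$ be stably regular coherent, and $N=k\oplus\overline N$ an augmented dg $k$-algebra such that $\overline N$ has Tor-amplitude $\geq1$. Then $\bbK(N\,|\,k)\simeq0$.
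\end{corollary}
\begin{proof}
Theorem~\ref{thm:BL}\,(i) applies to $N[t_1^{\pm1},\ldots,t_r^{\pm1}]$ for every $r\geq 0$. By Bass' fundamental theorem for dg algebras (see \cite{CK}), $\bbK_{-r}(N)$ is a natural direct summand of $\bbK_0(N[t_1^{\pm1},\ldots,t_r^{\pm1}])$. This gives the negative degrees.
\end{proof}

\begin{theorem}[{Land--Tamme \cite{LT1}}]\label{thm:LT}
\leavevmode
\begin{itemize}
\item[(i)] Let $R=R'\times_{S'}S$ be a homotopy pullback of dg $k$-algebras. There is a commutative square of dg $k$-algebras
$$\xymatrix@R=1.2pc{R\ar[r]\ar[d]&S\ar[d]\\ R'\ar[r]&C}$$
which every localizing invariant sends to a homotopy pullback. The underlying complex of $C$ is $R'\otimes_RS$, and the maps to $C$ are the canonical ones.
\item[(ii)] A truncating invariant inverts $R\to R/I$ for every nilpotent ideal $I$ of an ordinary algebra $R$, and it satisfies cdh descent on noetherian $k$-schemes.
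\item[(iii)] Homotopy $K$-theory $KH$ is truncating.
\end{itemize}
\end{theorem}

\section{Cell attachments}

\subsection{The link of a cell}
Let $R$ be a dg $k$-algebra, homotopically flat over $k$, and let $f\in R$ be a cycle of degree $m+1$. We denote by $R\langle\xi\rangle$ the dg $k$-algebra obtained by freely adjoining a variable $\xi$ of degree $m$ with $d\xi=f$. We say that it is obtained by attaching a \emph{cell of degree $m$}. Its filtration by the number of occurrences of $\xi$ has graded pieces
\begin{equation}\label{eq:graded}
R\otimes_k(R[-m])^{\otimes j}\,,\qquad j\geq0\,.
\end{equation}

\begin{definition}
Let $\alpha$ and $\beta$ be closed symbols of degrees $0$ and $m+1$. The \emph{link} of the cell is the augmented dg algebra
$$R_f=k\oplus\alpha R\beta\,,\qquad(\alpha r\beta)(\alpha r'\beta)=\alpha\,rfr'\beta\,.$$
As a complex, its augmentation ideal is $R[-m-1]$.
\end{definition}

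\begin{proposition}\label{prop:link}
For every localizing invariant $E$, there is an equivalence, natural in $E$,
$$E(R\langle\xi\rangle\,|\,R)\simeq E(R_f\,|\,k)[1]\,.$$
\end{proposition}
\begin{proof}
Let $\cM$ be the dg category with two objects $u$ and $c$ and with
$$\cM(u,u)=R\,,\quad\cM(u,c)=\alpha R\,,\quad\cM(c,u)=R\beta\,,\quad\cM(c,c)=R_f\,.$$
Composition is concatenation, subject to the rule $\beta\alpha=f$. We compute the Drinfeld quotients \cite{Drinfeld} of $\cM$ by each of its two objects.

In $\cM/u$, the endomorphism complex of $c$ is the cone of the composition map $\alpha R\otimes_RR\beta\to R_f$. This map is an isomorphism onto the augmentation ideal. So the composite $k\to R_f\to\cM/u$ is a Morita equivalence.

The quotient $\cM/c$ is obtained by freely adjoining an endomorphism $\epsilon$ of $c$ of degree $-1$, with $d\epsilon=1_c$. Since $R_f=k\oplus\alpha R\beta$, the graded endomorphism algebra of $u$ in $\cM/c$ is obtained from $R$ by freely adjoining the elements $\xi_j=\beta\epsilon^j\alpha$ for $j\geq1$. Their differentials are
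$$d\xi_1=\pm f\,,\qquad d\xi_{2j}=0\,,\qquad d\xi_{2j+1}=\pm\xi_{2j}\qquad(j\geq1)\,.$$
The $\xi_j$ with $j\geq2$ span a contractible complex. Hence $\xi\mapsto\pm\xi_1$ defines a Morita equivalence $R\langle\xi\rangle\to\cM/c$ which extends $R\to\cM/c$.

We thus have two fiber sequences
$$E(R)\to E(\cM)\to E(k)\qquad\text{and}\qquad E(R_f)\to E(\cM)\to E(R\langle\xi\rangle)\,.$$
By the second one, the cone of $E(R)\oplus E(R_f)\to E(\cM)$ is $E(R\langle\xi\rangle\,|\,R)$. By the first one, it is also the cone of a retraction $E(R_f)\to E(k)$ of the unit map, and this cone is $E(R_f\,|\,k)[1]$.
\end{proof}

\subsection{Descending induction on the degree}
In this subsection the base ring is a principal ideal domain $\Lambda$; in practice it is $\bbZ$ or a field. A complex of free $\Lambda$-modules is homotopically flat. If its terms vanish in degrees $<c$, it has Tor-amplitude $\geq c$.

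\begin{definition}
A dg $\Lambda$-algebra is \emph{admissible} if its terms are free $\Lambda$-modules and vanish in negative degrees. For $n\geq1$, we denote by $\mathsf B_n$ the class of admissible augmented dg algebras $B=\Lambda\oplus\overline B$ such that the terms of $\overline B$ vanish in degrees $<n$.
\end{definition}

\begin{lemma}\label{lem:cellular}
Every $B\in\mathsf B_n$ is quasi-isomorphic to a dg algebra obtained from $\Lambda$ by a transfinite sequence of attachments of cells of degree $\geq n$.
\end{lemma}
\begin{proof}
We use the cobar construction of the bar construction of $B$. This is the tensor algebra $T(V)$ on
$$V=\bigoplus_{w\geq1}V_w\,,\qquad V_w=(\overline B[1])^{\otimes w}[-1]\,.$$
The counit $T(V)\to B$ is a quasi-isomorphism. Indeed, filter by the total number $w$ of factors $\overline B$. The graded piece of index $1$ is $\overline B$. For $w\geq2$, the graded piece is the tensor product of $\overline B^{\otimes w}$ with $w-1$ contractible two-term complexes.

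The graded module $V_w$ is free, and it vanishes in degrees below $w(n-1)+1$, which is at least $n$. On $V_w$, the differential of $T(V)$ is the sum of the internal differential of $V_w$ and of a map into $T(V_1\oplus\cdots\oplus V_{w-1})$. As $\Lambda$ is a principal ideal domain, the cycles of the internal differential form a free direct summand of $V_w$ with a free complement. Choose homogeneous bases of both. Well-order the resulting basis of $V$ by increasing $w$, putting the cycles first for each $w$. The differential of each basis element then involves only earlier ones.
\end{proof}

Let $E$ be a finitary localizing invariant of dg $\Lambda$-categories, and let $i\in\bbZ\cup\{-\infty\}$. We consider two properties.
\begin{itemize}
\item[$\mathrm C(n,i)$:] for every admissible $R$ and every cell $\xi$ of degree $\geq n$, we have $\pi_jE(R\langle\xi\rangle\,|\,R)=0$ for $j\geq i$.
\item[$\mathrm P(n,i)$:] for every $B\in\mathsf B_n$, we have $\pi_jE(B\,|\,\Lambda)=0$ for $j\geq i$.
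\end{itemize}

\begin{proposition}\label{prop:descent}
For $n\geq1$ we have the implications
$$\mathrm C(n,i)\Longrightarrow\mathrm P(n,i)\Longrightarrow\mathrm C(n-1,i+1)\,.$$
In particular, $\mathrm P(n,i)$ implies $\mathrm P(1,i+n-1)$, and it implies that $\pi_jE(\Lambda[t]\,|\,\Lambda)=0$ for $j\geq i+n$.
\end{proposition}
\begin{proof}
All the intermediate algebras in Lemma~\ref{lem:cellular} are admissible. The spectra whose homotopy groups vanish in degrees $\geq i$ are stable under extensions and filtered colimits. Since $E$ is finitary, the first implication follows by transfinite induction.

If $R$ is admissible and $|\xi|\geq n-1$, then the link $R_f=\Lambda\oplus R[-|\xi|-1]$ belongs to $\mathsf B_n$. So Proposition~\ref{prop:link} gives the second implication.

By iteration, $\mathrm P(n,i)$ implies $\mathrm P(1,i+n-1)$ and then $\mathrm C(0,i+n)$. Finally, $\Lambda[t]$ is obtained from $\Lambda$ by attaching a cell of degree $0$ along $f=0$.
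\end{proof}

\section{Homotopy invariance}

In this section $k$ is stably regular coherent, and $\Lambda\to k$ is a ring homomorphism from a principal ideal domain. We fix a homotopically flat dg $k$-algebra $A$ of Tor-amplitude $\geq-a$ and of Hochschild dimension $\leq b$, with $a,b\geq0$.

\subsection{Cells of large degree}
\begin{lemma}\label{lem:onecell}
Let $\cS$ be a homotopically flat dg $k$-algebra of Tor-amplitude $\geq-a$, and $\eta$ a cell of degree $\geq a$. Then $\cS\langle\eta\rangle$ is homotopically flat of Tor-amplitude $\geq-a$, and $\bbK(\cS)\to\bbK(\cS\langle\eta\rangle)$ is an equivalence.
\end{lemma}
\begin{proof}
The complex $\cS[-|\eta|]$ has Tor-amplitude $\geq0$, so the first claim follows from \eqref{eq:graded}. The augmentation ideal of the link is $\cS[-|\eta|-1]$, which has Tor-amplitude $\geq1$. The second claim therefore follows from Corollary~\ref{cor:BL} and Proposition~\ref{prop:link}.
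\end{proof}

\begin{proposition}\label{prop:large}
Let $R$ be an admissible dg $\Lambda$-algebra and $\xi$ a cell of degree $m\geq a+b$. Then
$$\bbK(A\otimes_\Lambda R)\too\bbK(A\otimes_\Lambda R\langle\xi\rangle)$$
is an equivalence.
\end{proposition}
\begin{proof}
Put $\cR=A\otimes_\Lambda R$ and $f=d\xi$. The dg $k$-algebra $\cR$ is homotopically flat of Tor-amplitude $\geq-a$. Let $\rho:Q\to A$ and $(q_\lambda)$ be as in Definition~\ref{def:hdim}. Consider the graded tensor algebra
$$\cR'=T_{\cR}\big(\cR\otimes_A(Q\otimes_\Lambda\Lambda\xi)\otimes_A\cR\big)\,.$$
We give it the differential which extends that of $\cR$ and satisfies
$$d(q\otimes\xi)=dq\otimes\xi+(-1)^{|q|}\rho(q)\otimes f\,.$$

The assignment $q\otimes\xi\mapsto\rho(q)\otimes\xi$ defines a morphism $\cR'\to A\otimes_\Lambda R\langle\xi\rangle$ of dg algebras under $\cR$. Filter both sides by the number $j$ of occurrences of $\xi$. On the $j$-th graded piece, this morphism is the tensor product of
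$$\rho^{\otimes j}:Q^{\otimes_Aj}\too A$$
with the identity of $R\otimes_\Lambda(R[-m])^{\otimes j}$. Since $Q$ is homotopically flat over $A$ on either side, $\rho^{\otimes j}$ is a quasi-isomorphism. Hence $\cR'\to A\otimes_\Lambda R\langle\xi\rangle$ is a quasi-isomorphism.

As $Q$ is free over $A^e$, the graded $k$-algebra $\cR'$ is obtained from $\cR$ by freely adjoining the variables $\xi_\lambda=q_\lambda\otimes\xi$. The differential of $\xi_\lambda$ involves only $\cR$ and the $\xi_\mu$ with $\mu<\lambda$. So $\cR\to\cR'$ is a transfinite sequence of cell attachments over $k$, and the cells have degree $|q_\lambda|+m\geq a$. By transfinite induction, Lemma~\ref{lem:onecell} applies at every step. Since $\bbK$ is finitary, $\bbK(\cR)\to\bbK(\cR')$ is an equivalence.
\end{proof}

\subsection{$K$-regularity}
\begin{theorem}\label{thm:regular}
Let $k$ be a stably regular coherent ring. Let $A$ be a dg $k$-algebra of finite Hochschild dimension whose Tor-amplitude is bounded below, for instance a smooth and proper one.
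\begin{itemize}
\item[(i)] The map $\bbK(A)\to\bbK(A[t_1,\ldots,t_n])$ is an equivalence for every $n\geq0$.
\item[(ii)] If $k$ is a field, and $B$ is a dg $k$-algebra lying in degrees $\geq0$ with $H^0B=k$, then $\bbK(A)\to\bbK(A\otimes_kB)$ is an equivalence.
\end{itemize}
\end{theorem}
\begin{proof}
A smooth and proper dg algebra satisfies the hypotheses, by Lemma~\ref{lem:hdim} and because a perfect complex has bounded Tor-amplitude.

By Proposition~\ref{prop:large}, the finitary localizing invariant $E=\bbK(A\otimes_\Lambda-)$ has property $\mathrm C(a+b+1,-\infty)$. By Proposition~\ref{prop:descent}, it has property $\mathrm P(1,-\infty)$, and $E(\Lambda)\to E(\Lambda[t])$ is an equivalence.

Taking $\Lambda=\bbZ$, we obtain (i) for $n=1$. The dg algebra $A[t]$ satisfies the same hypotheses as $A$, so (i) follows by induction on $n$.

For (ii), take $\Lambda=k$. A strictly unital minimal $A_\infty$-model of $B$ is augmented, for degree reasons. The cobar construction of its bar construction is quasi-isomorphic to $B$, and it belongs to $\mathsf B_1$ by the degree count of Lemma~\ref{lem:cellular}. So (ii) follows from $\mathrm P(1,-\infty)$.
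\end{proof}

Assertion (ii) contains a d\'evissage theorem with coefficients. If $R$ is a finite-dimensional local algebra with residue field $k$, then $\cD^b(\mathrm{mod}\text{-}R)=\perf(B)$ for $B=\bbR\Hom_R(k,k)$. Hence $\bbK(A\otimes\cD^b(\mathrm{mod}\text{-}R))\simeq\bbK(A)$.

\begin{remark}
Neither hypothesis on $A$ can be dropped, even over a field $k$. The algebra of dual numbers $k[\varepsilon]$ is proper, and the unit $1+\varepsilon t$ gives a non-zero class in $NK_1(k[\varepsilon])$. The free dg algebra $k\langle y\rangle$ with $|y|=-1$ and $dy=0$ is smooth, but it is unbounded in negative degrees. The link of the cell $y$ is $k[\varepsilon]$, so Proposition~\ref{prop:link} gives $NK_2(k\langle y\rangle)\simeq NK_1(k[\varepsilon])\neq0$.
\end{remark}

\section{Enlarging a category of perfect modules}

Here $k$ is again an arbitrary commutative ring. For a right module $x$ over a dg algebra $\cR$, we write $x^\vee$ for the left module $\bbR\Hom_{\cR}(x,\cR)$. The next proposition describes a pushout along a fully faithful functor. Such pushouts are well known to behave well, and we include a proof because we need the formula in (i).

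\begin{proposition}\label{prop:enlarge}
Let $\cR\to\cS$ be a morphism of dg $k$-algebras, and $C$ its cone as an $\cR$-bimodule. Let $\cE\subset\cD(\cR)$ be an essentially small thick subcategory containing $\cR$. There is a $k$-linear exact functor $G:\cE\to\cE'$, whose image generates $\cE'$ as a thick subcategory, with the following properties.
\begin{itemize}
\item[(i)] For $x,y\in\cE$, the cone of $\bbR\Hom(x,y)\to\bbR\Hom(Gx,Gy)$ is $y\otimes_{\cR}C\otimes_{\cR}x^\vee$.
\item[(ii)] For every localizing invariant $E$, we have $E(\cS\,|\,\cR)\simeq E(\cE'\,|\,\cE)$.
\end{itemize}
\end{proposition}
\begin{proof}
The inclusion $\perf(\cR)\subset\cE$ extends to a fully faithful colimit preserving functor $\iota:\cD(\cR)\to\Ind(\cE)$. Its right adjoint $r=\bbR\Hom(\cR,-)$ preserves colimits, and $r(y)=y$ for $y\in\cE$. For $x\in\cE$ and $Z\in\cD(\cR)$, we have
\begin{equation}\label{eq:nuclear}
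\bbR\Hom(x,\iota Z)\simeq Z\otimes_{\cR}x^\vee\,,
\end{equation}
because both sides preserve colimits in $Z$ and they agree for $Z=\cR$.

Let $\cD$ be the $\infty$-category of pairs $(X,Y)$, with $X\in\Ind(\cE)$ and $Y\in\cD(\cS)$, equipped with an equivalence $rX\simeq Y$ of $\cR$-modules. It is presentable, stable and $k$-linear. Its two projections $p_1$ and $p_2$ preserve limits and colimits.

The left adjoint of $p_2$ is $\iota':Y\mapsto(\iota Y,Y)$, and it is fully faithful. The left adjoint of $p_1$ is
$$G:X\longmapsto(X',\,rX\otimes_{\cR}\cS)\,,$$
where $X'$ is the pushout of $X\leftarrow\iota rX\to\iota(rX\otimes_{\cR}\cS)$. Indeed, by the universal property of this pushout, a morphism from $GX$ to a pair $(X_1,Y_1)$ is the same as a morphism $X\to X_1$.

The functor $p_1$ is conservative and preserves colimits. So $\cD$ is compactly generated by $G(\cE)$, and we let $\cE'$ be its subcategory of compact objects. The cone of the unit $X\to X'$ is $\iota(rX\otimes_{\cR}C)$. Together with \eqref{eq:nuclear}, this proves (i).

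Passing to right adjoints shows that $G\iota\simeq\iota'(-\otimes_{\cR}\cS)$. So $G$ induces a functor
$$\Ind(\cE)/\iota\cD(\cR)\too\cD/\iota'\cD(\cS)\,.$$
Its right adjoint is the functor $\ker(p_2)\to\ker(r)$ induced by $p_1$, which is an equivalence by the definition of $\cD$. Hence $\cE/\perf(\cR)\to\cE'/\perf(\cS)$ is a Morita equivalence. Comparing the two localization sequences gives (ii).
\end{proof}

\section{Truncating invariants}

Let $k$ be any commutative ring, and $A$ a smooth dg $k$-algebra lying in degrees $\leq a$, with $a\geq0$. As $A$ is a retract of a finite extension of shifts of $A^e$, there is an integer $b\geq0$ such that $-\otimes_{A^e}A$ sends bimodules in degrees $\leq0$ to complexes in degrees $\leq b$.

\subsection{Highly connected extensions}
Let $R$ be a connective dg $k$-algebra, and put $\cR=A\otimes_kR$.

\begin{lemma}\label{lem:tensor}
If $M$ is a right $\cR$-module in degrees $\leq p$, and $N$ is a left $\cR$-module in degrees $\leq q$, then $M\otimes_{\cR}N$ lies in degrees $\leq p+q+b$.
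\end{lemma}
\begin{proof}
We have $M\otimes_{\cR}N\simeq(M\otimes_RN)\otimes_{A^e}A$. Since $R$ is connective, $M\otimes_RN$ lies in degrees $\leq p+q$.
\end{proof}

\begin{lemma}\label{lem:generator}
There is a module $P\in\cD(\cR)$ in degrees $\leq0$ such that $\bbR\End(P)$ is connective, $P^\vee$ lies in degrees $\leq a$, and $\cR$ belongs to the thick subcategory generated by $P$.
\end{lemma}
\begin{proof}
Let $\cW$ be the class of modules $X$ such that $\bbR\Hom(X,Y)$ lies in degrees $\leq0$ whenever $Y$ does. It contains $\cR[-i]$ for $i\geq0$, and it is stable under sums and extensions. It also contains the colimit of any sequence $0=X_0\to X_1\to\cdots$ whose successive cones lie in $\cW$. Indeed, for $Y$ in degrees $\leq 0$, the tower $H^0\bbR\Hom(X_n,Y)$ has surjective transition maps, so its $\lim^1$ vanishes.

Let $X\in\cW$ lie in degrees $\leq j$, with $j\geq1$. Take the cone of a map $\bigoplus\cR[-i]\to X$, with all $i\geq1$, which is surjective on cohomology in positive degrees. Repeat this countably many times and pass to the colimit. We obtain a map $X\to P_X$ where $P_X$ lies in degrees $\leq0$. Its cone $X^+$ is the colimit of a sequence whose successive cones are sums of modules $\cR[-i]$ with $i\geq0$. So $X^+\in\cW$, and hence $P_X\in\cW$. For $i\geq1$ we have $H^i(X^+)\simeq H^{i+1}(X)$, so $X^+$ lies in degrees $\leq j-1$.

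Now start from $X=\cR$, which lies in $\cW$ and in degrees $\leq a$, and apply this step $a$ times. We find $a+1$ modules, each in $\cW$ and in degrees $\leq0$, such that $\cR$ is an iterated extension of their shifts. Let $P$ be their direct sum. The assertions on $\bbR\End(P)$ and on $P^\vee$ hold because $P\in\cW$.
\end{proof}

\begin{proposition}\label{prop:high}
Let $E$ be a truncating invariant, and $R\to S$ a morphism of connective dg $k$-algebras whose cone lies in degrees $\leq-2a-2b-2$. Then $E(A\otimes R)\to E(A\otimes S)$ is an equivalence.
\end{proposition}
\begin{proof}
The cone $C$ of $\cR\to\cS=A\otimes S$ lies in degrees $\leq-a-2b-2$. Let $P$ be as in Lemma~\ref{lem:generator}, and apply Proposition~\ref{prop:enlarge} to the thick subcategory $\cE$ generated by $P$. Then $\cE\to\cE'$ is induced by the morphism of dg algebras
$$\bbR\End(P)\too\bbR\End(GP)\,.$$
The cone of this morphism is $P\otimes_{\cR}C\otimes_{\cR}P^\vee$. By two applications of Lemma~\ref{lem:tensor}, it lies in degrees $\leq(-a-2b-2)+a+2b=-2$. So both dg algebras are connective and they have the same $H^0$. Since $E$ is truncating, $E(\cE'\,|\,\cE)\simeq0$, and therefore $E(\cS\,|\,\cR)\simeq0$.
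\end{proof}

\subsection{Descending the Postnikov tower}
For $R$ connective and $m\geq0$, write $R_m=\tau^{\geq-m}R$. We say that a localizing invariant $F$ is \emph{$m$-truncating} if $F(R)\simeq F(R_m)$ for every connective $R$. The following lemma is \cite[Lemma~3.1]{LMMT}; we recall its proof to make clear that it works over $k$.

\begin{lemma}\label{lem:LMMT}
An $m$-truncating localizing invariant is truncating.
\end{lemma}
\begin{proof}
Let $m\geq1$. It suffices to show that $F(R_m)\to F(R_{m-1})$ is an equivalence. The map $R_m\to R_{m-1}$ is a square-zero extension \cite[\S7.4.1]{Lurie}. So, with $M=H^{-m}R$, the algebra $R_m$ is a homotopy pullback of two maps $R_{m-1}\to R_{m-1}\oplus M[m+1]$.

Let $C$ be the dg algebra given by Theorem~\ref{thm:LT}\,(i). The cone of $R_{m-1}\to C$ is $M[m+1]\otimes_{R_m}R_{m-1}$, which lies in degrees $\leq-m-1$. So $C$ is connective and $C_m\simeq R_{m-1}$. Hence $F(R_{m-1})\to F(C)$ is an equivalence. By the pullback square, so is $F(R_m)\to F(R_{m-1})$.
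\end{proof}

\begin{theorem}\label{thm:truncating}
Let $k$ be a commutative ring. Let $A$ be a smooth dg $k$-algebra whose cohomology vanishes in large degrees, for instance a smooth and proper one. If $E$ is a truncating invariant, then so is $E(A\otimes_k-)$.
\end{theorem}
\begin{proof}
The cone of $R\to R_m$ lies in degrees $\leq-m-2$. By Proposition~\ref{prop:high}, the localizing invariant $E(A\otimes-)$ is $(2a+2b)$-truncating. Lemma~\ref{lem:LMMT} concludes the proof.
\end{proof}

\section{Rings of finite weak dimension}

The two constructions can be combined to treat rings for which only one-sided resolutions are available.

\begin{theorem}\label{thm:weak}
Let $A$ be an associative ring of weak global dimension at most $d$. Then $\bbK_i(A)\to\bbK_i(A[t])$ is an isomorphism for every $i\geq d$.
\end{theorem}
\begin{proof}
Take $\Lambda=\bbZ$ and $E=\bbK(A\otimes_{\bbZ}-)$. The map in question is split injective. So, by Proposition~\ref{prop:descent}, it suffices to prove $\mathrm P(d+1,-1)$. Let $B\in\mathsf B_{d+1}$.

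Let $\cE\subset\cD(A)$ consist of the complexes with bounded cohomology whose cohomology groups have cardinality at most $\max(|A|,\aleph_0)$. It is thick and essentially small, and the standard $t$-structure on it is bounded. It is stable under $x\mapsto\bigoplus_{\bbN}x$, so $\bbK(\cE)\simeq0$ by Eilenberg's swindle. Applying Proposition~\ref{prop:enlarge} to $A\to A\otimes B$, we obtain $G:\cE\to\cE'$ with $E(B\,|\,\bbZ)\simeq\bbK(\cE')$.

Let $x$ and $y$ be modules in the heart of $\cE$. The cone of $\bbR\Hom(x,y)\to\bbR\Hom(Gx,Gy)$ is
$$(y\otimes_Ax^\vee)\otimes_{\bbZ}\overline B\,.$$
Here $x^\vee$ lies in degrees $\geq0$, the module $y$ has flat dimension at most $d$, and $\overline B$ has Tor-amplitude $\geq d+1$. So the cone lies in degrees $\geq1$, and $G$ is fully faithful on the heart.

By Theorem~\ref{thm:BL}\,(ii), $\cE'$ has a bounded $t$-structure and $\bbK_i(\cE')=0$ for $i\geq0$. Finally, $\bbK_{-1}$ vanishes on every stable $\infty$-category with a bounded $t$-structure \cite{AGH}.
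\end{proof}

\begin{remark}
Each step of the induction loses one degree, and the starting point only controls the degrees $\geq-1$. This is the source of the restriction $i\geq d$; we do not know whether it is necessary. In Theorem~\ref{thm:regular} the starting point is an equivalence of spectra, so nothing is lost.
\end{remark}

\section{Motives and Chern characters}\label{sec:applications}

Throughout this section, $\cA$ is a smooth and proper dg category over $k$.

\begin{corollary}
Let $k$ be stably regular coherent. Then $\bbK(\cA)\simeq KH(\cA)$, and
$$\bbK_n(\cA[t,t^{-1}])\simeq\bbK_n(\cA)\oplus\bbK_{n-1}(\cA)\,,\qquad n\in\bbZ\,.$$
The localization functor from localizing motives to $\bbA^1$-invariant localizing motives is fully faithful on non-commutative mixed motives.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:regular}, the simplicial spectrum $\bbK(\cA\otimes k[\Delta^\bullet])$ which defines $KH(\cA)$ is constant, and the $NK$-terms in Bass' fundamental theorem vanish.

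For the last assertion, it suffices to consider morphisms between the motives of two smooth and proper dg categories $\cA$ and $\cB$. By \eqref{eq:corep} and its $\bbA^1$-invariant analogue \cite{Tabuada}, the map on spectra of morphisms is $\bbK(\cA^{\op}\otimes\cB)\to KH(\cA^{\op}\otimes\cB)$. It is an equivalence because $\cA^{\op}\otimes\cB$ is smooth and proper.
\end{proof}

\begin{corollary}\label{cor:DGM}
Let $k$ be any commutative ring, and $I$ a nilpotent ideal of a $k$-algebra $R$. The cyclotomic trace gives a homotopy pullback
$$\xymatrix@R=1.2pc{
\bbK(\cA\otimes R)\ar[r]\ar[d]&TC(\cA\otimes R)\ar[d]\\
\bbK(\cA\otimes R/I)\ar[r]&TC(\cA\otimes R/I)\,.}$$
If $\bbQ\subset k$, the same holds for the Chern character to negative cyclic homology over $\bbQ$, and the relative groups satisfy
$$\bbK_n(\cA\otimes R,\,\cA\otimes I)\simeq HC_{n-1}(\cA\otimes R,\,\cA\otimes I)\,,\qquad n\in\bbZ\,.$$
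In that case, a class in $\bbK_n(\cA\otimes R/I)$ lifts to $\bbK_n(\cA\otimes R)$ if and only if its Chern character lifts to $HC^-_n(\cA\otimes R)$.
\end{corollary}
\begin{proof}
The fiber of $\bbK\to TC$ is truncating \cite{DGM}. In characteristic zero, so are the fiber of $\bbK\to HC^-$ \cite{Good2} and periodic cyclic homology $HP$ \cite{Good1}. By Theorems~\ref{thm:truncating} and \ref{thm:LT}\,(ii), these three invariants invert $\cA\otimes R\to\cA\otimes R/I$. This gives the two pullback squares, and the lifting criterion follows from the second one. The formula for the relative groups follows from the fiber sequence $HC[1]\to HC^-\to HP$.
\end{proof}

Taking $k=F[[t]]$ and $R=k/t^n$, with $F$ a field of characteristic zero, we obtain a lifting criterion for any smooth and proper deformation of a dg category. For smooth projective schemes, compare \cite{BEK}.

Our last result extends to smooth and proper dg categories the description of $KH$ as a cdh-sheafification given in \cite{KST}. For a localizing invariant $E$, let $L_{\cdh}E(\cA)$ be the value at $\mathrm{Spec}(k)$ of the cdh-sheafification of the presheaf $Y\mapsto E(\cA\otimes\perf(Y))$ on $k$-schemes of finite type.

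\begin{corollary}
Let $k$ be noetherian of finite Krull dimension. Then $L_{\cdh}\bbK(\cA)\simeq KH(\cA)$, and there is a homotopy pullback
$$\xymatrix@R=1.2pc{
\bbK(\cA)\ar[r]\ar[d]&TC(\cA)\ar[d]\\
KH(\cA)\ar[r]&L_{\cdh}TC(\cA)\,.}$$
\end{corollary}
\begin{proof}
By Theorems~\ref{thm:truncating} and \ref{thm:LT}, the presheaves defined by $KH$ and by the fiber of $\bbK\to TC$ are cdh sheaves. Since sheafification is exact, the square is a pullback if $KH(\cA)$ is replaced by $L_{\cdh}\bbK(\cA)$.

It remains to show that $\bbK\to KH$ induces an equivalence of cdh sheaves. The cdh topos of $k$ is hypercomplete, and henselian valuation rings form a conservative family of points; see \cite{EHIK}. Both invariants are finitary, so the map on the stalks at such a ring $V$ is $\bbK(\cA\otimes_kV)\to KH(\cA\otimes_kV)$. This is an equivalence by Theorem~\ref{thm:regular}, applied over $V$.
\end{proof}

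\end{document}
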